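```latex
\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,mathrsfs,enumerate}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newcommand{\bB}{\mathbb{B}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fW}{\mathfrak{W}}
\newcommand{\uH}{\mathbf{H}}
\newcommand{\uD}{\mathbf{D}}
\newcommand{\rC}{\mathrm{C}}
\newcommand{\AB}{\mathrm{A}(\mathbb{B}_d)}
\newcommand{\HB}{H^\infty(\mathbb{B}_d)}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\ol}{\overline}
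\newcommand{\wt}{\widetilde}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\Lat}{\operatorname{Lat}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\title[Uniform dual algebras]{Uniform dual algebras: Henkin functionals, invariant subspaces and hyperreflexivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Henkin measures entered operator theory through Scott Brown's method, which produces invariant subspaces by writing weak-$*$ continuous functionals as vector functionals. We show that the method succeeds under a single hypothesis. Let $\A$ be a unital weak-$*$ closed algebra of Hilbert space operators whose norm is equivalent to the spectral radius. Then every weak-$*$ continuous functional on $\A$ is a vector functional, and every approximate factorization is close to an exact one. On a separable space, $\A$ is moreover reflexive, and even hyperreflexive, with a distance constant depending only on the constant of equivalence. No dilation, no condition on the spectrum and no bound on the number of generators is assumed. In particular, the theorems of Bercovici, Chevreau and Brown--Chevreau on contractions with an isometric functional calculus extend to every weak-$*$ continuous representation of $H^\infty(\Omega)$ that is bounded below, on any domain in any dimension. The factorization rests on the rotation invariance of Gaussian vectors and uses no function theory.
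\end{abstract}
\maketitle

\section{Introduction}

The question studied in this paper is when the weak-$*$ continuous functionals on an operator algebra are given by pairs of vectors. We begin with the classical case behind it.

Let $\bB_d\subset\bC^d$ be the open unit ball, $\bS_d$ the unit sphere and $\AB$ the ball algebra. A measure on $\bS_d$ is a \emph{Henkin measure} precisely when integration against it extends from $\AB$ to a weak-$*$ continuous functional on $\HB$; see \cite[Chapter 9]{rudin} and \cite[Section 5.1]{CT}. Suppose that a commuting tuple $T=(T_1,\ldots,T_d)$ on a Hilbert space $\cH$ has a weak-$*$ continuous $\HB$-functional calculus. Given a Henkin measure $\mu$, one may try to find $h,k\in\cH$ with
\begin{equation}\label{Eq:intro}
\int_{\bS_d}f\,d\mu=\langle f(T)h,k\rangle,\quad f\in\AB.
\end{equation}
If this can be done for a measure representing the origin, then $T$ has a non-trivial invariant subspace. This is the method of Brown \cite{brown}, and it is the use to which Eschmeier put Henkin measures in \cite{esch97},\cite{esch99},\cite{esch01}. Clou\^atre and Timko \cite{CT} subsequently defined Henkin functionals on an arbitrary operator algebra, and set out to characterize them. Their description is in terms of absolute continuity. For the Drury--Arveson space there is also a description of Henkin measures in terms of energy \cite{CH}. We look for a description of the form \eqref{Eq:intro}, since that is the one which yields invariant subspaces.

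A unital weak-$*$ closed subalgebra of $B(\cH)$ is called a \emph{dual algebra}. It has \emph{property $(\mathbb{A}_1)$} if each of its weak-$*$ continuous functionals has the form $a\mapsto\langle ah,k\rangle$; see \cite{BFP}. It is \emph{reflexive} if it contains every operator that leaves all of its invariant subspaces invariant. In one variable these properties have a long history. Olin and Thomson \cite{OT} established both for a subnormal operator. Agler \cite{agler} and Stampfli \cite{stampfli} extended Brown's invariant subspace theorem to the setting of spectral and $K$-spectral sets. For a contraction with an isometric $H^\infty(\bD)$-functional calculus, invariant subspaces were found by Brown, Chevreau and Pearcy \cite{BCP}, property $(\mathbb{A}_1)$ was proved by Bercovici \cite{berc88} and Chevreau \cite{chevreau}, and reflexivity by Brown and Chevreau \cite{BC}. Polynomially bounded operators were treated by Ambrozie and M\"uller \cite{AM} and by R\'ejasse \cite{rejasse}.

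The literature in several variables is less complete. Subnormal tuples have invariant subspaces \cite{yan}. They were shown to be reflexive under various additional hypotheses, such as an isometric functional calculus over the ball or over a strictly pseudoconvex or symmetric domain, or a sufficient supply of inner functions \cite{mccarthy},\cite{esch99},\cite{DE},\cite{didas},\cite{esch06}. Outside the subnormal class, the results known to us, such as those of \cite{esch97},\cite{esch01}, concern particular domains and assume a normal dilation, a rich spectrum or a stability condition.

The algebras on which these factorization theorems are proved have one feature in common. Write $r(a)$ for the spectral radius. We call a dual algebra $\A$ \emph{$K$-uniform} if
\[
\|a\|\leq K\,r(a),\quad a\in\A,
\]
and \emph{uniform} if this holds for some $K\geq1$. An equivalent requirement is that $\|a\|^2\leq K'\|a^2\|$ on $\A$ for some $K'$. The name is borrowed from Cassier \cite{cassier}. We prove that this feature alone is enough.

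The paper is arranged as follows.

Section \ref{S:prelim} collects elementary facts on the unit ball of the spectral radius and on its slices. Section \ref{S:fact} contains our first main result (Theorem \ref{T:fact}).

\begin{theoremx}\label{T:A}
Let $\A\subset B(\cH)$ be a $K$-uniform dual algebra, let $\phi$ be a weak-$*$ continuous functional on $\A$ and let $h_0,k_0\in\cH$. Assume that
\[
|\phi(a)-\langle ah_0,k_0\rangle|\leq\eps\|a\|,\quad a\in\A.
\]
Then there are $h,k\in\cH$ such that $\phi(a)=\langle ah,k\rangle$ for every $a\in\A$ and
\[
\|h-h_0\|\leq C\sqrt\eps,\qquad\|k-k_0\|\leq C\sqrt\eps,
\]
where $C$ depends only on $K$. In particular, $\A$ has property $(\mathbb{A}_1)$.
\end{theoremx}

As in Brown's method, the vectors are found by successive approximation. Two difficulties arise. The first is to replace a convex combination of vector functionals by a single one. We do this in Theorem \ref{T:vector}, by playing commutativity against the rotation invariance of a pair of independent Gaussian vectors. The second is to control the cross terms between old and new vectors. Here we observe that if neither vector can be improved separately, then the minimax theorem supplies two elements of $\A$ that remove both cross terms.

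Applied to the zero functional, Theorem \ref{T:A} gives invariant subspaces (Theorem \ref{T:inv}).

\begin{theoremx}\label{T:B}
A uniform dual algebra on a Hilbert space of dimension at least two has a non-trivial closed invariant subspace. If the algebra is infinite-dimensional, then its non-cyclic vectors are dense.
\end{theoremx}

A theme of \cite{CT} is that the Henkin property need not pass to absolutely continuous functionals. In Section \ref{S:Henkin} we show that a uniform dual algebra always has a band of Henkin measures large enough to represent its whole predual (Theorem \ref{T:model}).

\begin{theoremx}\label{T:C}
Let $\A$ be a uniform dual algebra on a separable Hilbert space. Then there are a probability measure $\mu$ and a weak-$*$ continuous unital homomorphism $\pi:\A\to L^\infty(\mu)$ such that $\|\pi(a)\|_\infty=r(a)$ for every $a\in\A$.
\end{theoremx}

Section \ref{S:hyper} is devoted to our second main result (Theorem \ref{T:hyper}). Let $\Lat\A$ be the set of orthogonal projections onto the closed invariant subspaces of $\A$, and put
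\[
\beta_\A(T)=\sup\{\|(I-P)TP\|:P\in\Lat\A\},\quad T\in B(\cH).
\]

\begin{theoremx}\label{T:D}
Let $\A$ be a $K$-uniform dual algebra on a separable Hilbert space $\cH$. Then
\[
\dist(T,\A)\leq C\beta_\A(T),\quad T\in B(\cH),
\]
where $C$ depends only on $K$. In particular, $\A$ is reflexive.
\end{theoremx}

An algebra satisfying such an inequality is called \emph{hyperreflexive}. The closest earlier results that we know are those of Davidson on the analytic Toeplitz algebra \cite{dav87}, of Bercovici on algebras with a much stronger factorization property \cite{berc98}, and of Kli\'s and Ptak on quasinormal operators \cite{KP}.

Section \ref{S:Ex} gives examples. The theorems apply to every weak-$*$ continuous $H^\infty(\Omega)$-functional calculus that is bounded below, and to every jointly subnormal family. We determine exactly when \eqref{Eq:intro} can be solved for all Henkin measures, and we draw consequences for the triples considered in \cite{CT}.

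Two limitations should be mentioned. Our constants are large, whereas \cite{berc88} gives the optimal factorization constant for a contraction. Also, the multiplier algebra of the Drury--Arveson space in two or more variables is not uniform, so our results do not apply to it.

\section{Preliminaries on uniform dual algebras}\label{S:prelim}

\subsection{The spectral ball}
Hilbert spaces are complex. A weak-$*$ continuous functional is called \emph{normal}. Every normal functional on a weak-$*$ closed subspace of $B(\cH)$ has a normal extension to $B(\cH)$. For $h,k\in\cH$ we write $h\otimes k$ for the functional $a\mapsto\langle ah,k\rangle$. We use without comment the standard fact that a weak-$*$ continuous linear map between dual Banach spaces which is bounded below is a weak-$*$ homeomorphism onto a weak-$*$ closed subspace. The letter $C$ denotes a constant that depends only on $K$ and may change from line to line.

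A \emph{disc} is a non-empty, convex, balanced, weak-$*$ compact subset $\D\subset B(\cH)$. For a normal functional $\rho$ we put $\|\rho\|_\D=\sup_{f\in\D}|\rho(f)|$. The first statement below is due to Hirschfeld and \.Zelazko \cite{HZ}.

\begin{lemma}\label{L:ball}
The following statements hold.
\begin{enumerate}[{\rm (i)}]
\item A unital Banach algebra in which $\|a\|\leq Kr(a)$ for every $a$ is commutative.
\item If $\A$ is a $K$-uniform dual algebra, then $\D_\A=\{a\in\A:r(a)\leq1\}$ is a disc.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The entire function $\lambda\mapsto e^{\lambda a}be^{-\lambda a}$ is bounded by $Kr(b)$, hence constant. Its derivative at $0$ is $ab-ba$.

(ii) By (i), $r$ is the supremum norm of the Gelfand transform. Thus $\D_\A$ is convex and balanced, and it is bounded by $K$. If a net $(a_i)$ in $\D_\A$ converges strongly to $a$, then $a\in\A$ and $a_i^n\to a^n$ strongly. Hence $\|a^n\|\leq K$ for all $n$, and $a\in\D_\A$. A bounded, convex, strongly closed set is weak-$*$ compact.
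\end{proof}

We abbreviate $\|\rho\|_{\D_\A}$ to $\|\rho\|_\A$, so that
\[
\|\rho|_\A\|\leq\|\rho\|_\A\leq K\|\rho|_\A\|.
\]
Let $\A_*$ be the space of normal functionals on $\A$, with the norm $\|\cdot\|_\A$. By Lemma \ref{L:ball} and the bipolar theorem, the dual of $\A_*$ is $\A$ with the norm $r$.

\subsection{Products of slices}
Let $0<\delta<1$. A \emph{$\delta$-slice} of a disc $\D$ is a set of the form
\[
\Sigma=\{f\in\D:\re\rho(f)\geq(1-\delta)\|\rho\|_\D\},
\]
where $\rho$ is normal and $\|\rho\|_\D>0$. Such a set is non-empty, convex and weak-$*$ compact. For any set $\Sigma$ of operators, $\Sigma^j$ denotes the set of products of $j$ elements of $\Sigma$, with $\Sigma^0=\{I\}$.

\begin{lemma}\label{L:measure}
Let $\psi$ be a linear functional on a commutative unital Banach algebra such that $|\psi(a)|\leq r(a)$ for every $a$. Let $u,f_0,\ldots,f_N$ have spectral radius at most $1$, and assume that $\re\psi(uf_j)\geq1-\delta$ for $0\leq j\leq N$. Then
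\[
r(f_1\cdots f_N)\geq1-N\delta\quad\text{and}\quad|\psi(f_1\cdots f_N)-\psi(f_0^N)|\leq3N\sqrt\delta.
\]
\end{lemma}
\begin{proof}
We use the same letter for an element and its Gelfand transform. There are a probability measure $\mu$ on the character space and a function $\gamma$ with $|\gamma|\leq1$ such that $\psi(a)=\int a\gamma\,d\mu$. Then $\int(1-|f_j|)\,d\mu\leq\delta$, and the first inequality follows from $1-\prod_j|f_j|\leq\sum_j(1-|f_j|)$. Next, we have
\[
|f_j-\ol{u\gamma}|^2\leq2-2\re(uf_j\gamma),
\]
so that $\|f_j-f_0\|_{L^2(\mu)}\leq2\sqrt{2\delta}\leq3\sqrt\delta$. The second inequality follows from $|f_1\cdots f_N-f_0^N|\leq\sum_j|f_j-f_0|$.
\end{proof}

\begin{lemma}\label{L:product}
Given an integer $N\geq1$ and $\eps>0$, the following holds for all sufficiently small $\delta$. If $\A$ is a uniform dual algebra and $\Sigma$ is a $\delta$-slice of $\D_\A$, then there is a normal functional $\psi$ with $\|\psi\|_\A=1$ and $\re\psi\geq1-\eps$ on $\Sigma^N$.
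\end{lemma}
\begin{proof}
Assume that $2N\delta<1$ and fix $f_0\in\Sigma$. The set $f_0^{N-1}\Sigma\subset\D_\A$ is convex and weak-$*$ compact. By Lemma \ref{L:measure} with $u=I$, it is disjoint from $(1-2N\delta)\D_\A$. Separating the two sets, we find a normal $\psi$ with $\|\psi\|_\A=1$ and
\[
\re\psi(f_0^{N-1}f)\geq1-2N\delta,\quad f\in\Sigma.
\]
Lemma \ref{L:measure} with $u=f_0^{N-1}$ now gives $\re\psi\geq1-2N\delta-3N\sqrt{2N\delta}$ on $\Sigma^N$.
\end{proof}

\section{Factorization: normal functionals are vector functionals}\label{S:fact}

\subsection{A single vector for a whole slice}
Lemma \ref{L:product} says that all products of elements of a slice are detected by one trace class operator. We now show that they are detected by one vector, with a bound that does not depend on the slice. In Section \ref{S:hyper} we will need this for operators that only almost commute, so we allow small errors from the outset.

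For a polynomial $p$ in non-commuting variables, let $\|p\|_1$ be the sum of the moduli of its coefficients. Let $\|p\|_\infty$ be the supremum of $|p|$ over scalars in the closed unit polydisc.

\begin{definition}
Let $\Sigma\subset B(\cH)$ be non-empty. We say that $\Sigma$ is:
\begin{enumerate}[{\rm (a)}]
\item \emph{$(K,N)$-tame} if
\[
\|p(f_1,\ldots,f_N)\|\leq K\|p\|_\infty+\|p\|_1/N
\]
for all $f_1,\ldots,f_N\in\Sigma$ and all $p$ of degree at most $N$ in $N$ non-commuting variables;
\item \emph{$N$-thick} if every operator in the weak-$*$ closed convex hull of $\Sigma^N$ has norm at least $1/2$.
\end{enumerate}
\end{definition}

If $\A$ is a $K$-uniform dual algebra, then $\D_\A$ is $(K,N)$-tame for every $N$, since $r(p(f_1,\ldots,f_N))\leq\|p\|_\infty$. By Lemma \ref{L:product}, its $\delta$-slices are $N$-thick once $\delta$ is small enough in terms of $N$.

The rotation in the last step of the next proof is the device familiar from Fernique's integrability theorem \cite{fernique}.

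\begin{theorem}\label{T:vector}
For each $K\geq1$ there are an integer $N=N(K)$ and a number $0<\eps=\eps(K)<1$ with the following property. If $\Sigma\subset B(\cH)$ is $(K,N)$-tame and $N$-thick, then there is a unit vector $x\in\cH$ such that $\|px\|\geq\eps$ for every $p\in\Sigma^3$.
\end{theorem}
\begin{proof}
The number $\eps$ is specified at the end of the proof, in terms of $K$ only. Given $\eps$, choose successively positive integers $n$, $m$ and $N$ such that
\[
n\eps^2>(3K+1)^2,\qquad2n\Big(1-\frac1{16n^2}\Big)^{m/2}\leq\frac12,\qquad N\geq\max\{mn+6,\,2n,\,4/\eps\}.
\]
Put $L=K+1$ and fix $f_0\in\Sigma$. By tameness, the elements of $\conv\Sigma^j$ have norm at most $L$ for $j\leq N$.

\emph{Step 1.} Separate the weak-$*$ closed convex hull of $\Sigma^N$ from the closed ball of radius $1/3$, and approximate the separating functional by one of finite rank. This gives finitely many vectors $x_i,y_i$ with $\sum_i\|x_i\|^2\leq1$ and $\sum_i\|y_i\|^2\leq1$, such that $\re\sum_i\langle qx_i,y_i\rangle\geq1/4$ for $q\in\conv\Sigma^N$. Put
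\[
|a|_2=\Big(\sum_i\|ax_i\|^2\Big)^{1/2},\quad a\in B(\cH).
\]
For $q\in\conv\Sigma^j$ with $j\leq N$ we have $1/4\leq|f_0^{N-j}q|_2\leq L|q|_2$. Thus
\begin{equation}\label{Eq:lower}
|q|_2\geq\frac1{4L},\quad q\in\conv\Sigma^j,\ 0\leq j\leq N.
\end{equation}

\emph{Step 2.} We claim that there are $j\leq mn$ and $e\in\conv\Sigma^j$ such that
\begin{equation}\label{Eq:flat}
|(f-f_0)e|_2\leq\eps,\quad f\in\Sigma.
\end{equation}
If not, then starting from $e_0=I$ we can choose $f_1,\ldots,f_n\in\Sigma$ recursively so that the operators
\[
d_j=(f_j-f_0)e_{j-1},\qquad e_j=\Big(\frac{f_j+f_0}2\Big)^me_{j-1}
\]
satisfy $|d_j|_2>\eps$ for $1\leq j\leq n$.

Replace $f_0,\ldots,f_n$ for a moment by scalars $z_0,\ldots,z_n$ in the closed unit disc. Then $\sum_j|d_j|\leq3$. Indeed, the terms before the first index $j$ with $|z_j-z_0|>1/(2n)$ add up to at most $1/2$. If there is such an index, then its term is at most $2$. The later terms add up to at most $1/2$, by the choice of $m$ and because $|(z_j+z_0)/2|^2\leq1-1/(16n^2)$.

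Tameness therefore gives $\|\sum_j\pm d_j\|\leq3K+2n/N\leq3K+1$ for every choice of signs. Averaging over the signs, we obtain $\sum_j|d_j|_2^2\leq(3K+1)^2$. This contradicts the choice of $n$, and the claim follows.

Put $p_0=f_0^3$, and let $p=f_1f_2f_3$ be any element of $\Sigma^3$. By tameness, $p-p_0$ is within $4/N\leq\eps$ of
\[
f_1f_2(f_3-f_0)+f_0f_1(f_2-f_0)+f_0^2(f_1-f_0).
\]
Using \eqref{Eq:flat}, \eqref{Eq:lower} and tameness once more, we find
\begin{equation}\label{Eq:three}
|(p-p_0)e|_2\leq4L\eps,\qquad|p_0^2e|_2\geq\frac1{4L},\qquad\|pp'-p'p\|\leq\eps
\end{equation}
for all $p,p'\in\Sigma^3$.

\emph{Step 3.} Suppose that the conclusion of the theorem fails. Let $V$ be the span of the vectors $ex_i$. Since the unit sphere of $V$ is compact, there is a Borel map $x\mapsto p(x)$ from $V$ to a finite subset of $\Sigma^3$ such that $\|p(x)x\|\leq\eps\|x\|$.

Let $\xi=\sum_ig_iex_i$, where the $g_i$ are independent standard Gaussian variables. Then $\bE\|a\xi\|^2=|ae|_2^2$ for every $a\in B(\cH)$, and in particular $\bE\|\xi\|^2\leq L^2$. Let $\xi_1,\xi_2$ be independent copies of $\xi$. Then
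\[
\xi_+=\frac{\xi_1+\xi_2}{\sqrt2}\quad\text{and}\quad\xi_-=\frac{\xi_1-\xi_2}{\sqrt2}
\]
are also independent copies of $\xi$. Put $p_1=p(\xi_1)$, $p_2=p(\xi_2)$ and $p_+=p(\xi_+)$. For random vectors, write $X\approx Y$ if $(\bE\|X-Y\|^2)^{1/2}\leq C\eps$. By construction,
\[
p_1\xi_1\approx0,\qquad p_2\xi_2\approx0,\qquad p_+\xi_+\approx0.
\]
By independence and the first inequality in \eqref{Eq:three},
\[
p_1\xi_2\approx p_0\xi_2,\qquad p_2\xi_1\approx p_0\xi_1,\qquad p_+\xi_-\approx p_0\xi_-.
\]
Hence $p_0\xi_-\approx(p_2-p_1)\xi_+$. All the operators involved have norm at most $L$ and commute up to $\eps$, so that
\[
p_0^2\xi_-\approx p_0p_+\xi_-\approx p_+p_0\xi_-\approx p_+(p_2-p_1)\xi_+\approx(p_2-p_1)p_+\xi_+\approx0.
\]
By \eqref{Eq:three}, this means that $1/(4L)\leq C\eps$. As $C$ depends only on $K$, we reach a contradiction if $\eps$ was chosen small enough.
\end{proof}

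\subsection{The iteration}
The next result improves an approximate factorization by a fixed proportion. Its last assertion is needed only in Section \ref{S:hyper}.

\begin{proposition}\label{P:step}
Let $K\geq1$, $N=N(K)$ and $0<\delta<1$. There are $C_0>0$ and $0<\theta<1$, depending only on $K$ and $\delta$, with the following property. Let $\D\subset B(\cH)$ be a $(K,N)$-tame disc of operators of norm at most $K$, all of whose $\delta$-slices are $N$-thick, and put $\eta=\sup_{f,g\in\D}\|fg-gf\|$. Let $\phi$ be a normal functional, let $h,k\in\cH$ and put $m=\|\phi-h\otimes k\|_\D$. Then there are $h',k'\in\cH$ of norm at most $C_0\sqrt m$ such that
\begin{equation}\label{Eq:step}
\|\phi-(h+h')\otimes(k+k')\|_\D\leq\theta m+\eta\sqrt m\,(\|h\|+\|k\|).
\end{equation}
Moreover, we can arrange that $h'=0$, or that $k'=0$, or that \eqref{Eq:step} also holds for the pair $(-h',-k')$.
\end{proposition}
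\begin{proof}
With $\eps=\eps(K)$, put
\[
s=\frac\delta{2K^3},\qquad\theta=1-\frac{s\eps}2,\qquad C_0=\frac{4K}{s\eps}.
\]
The case $m=0$ is trivial. Dividing $\phi$ by $m$ and the vectors by $\sqrt m$, we may assume that $m=1$. Let $\rho=\phi-h\otimes k$ and let $\Sigma$ be the $\delta$-slice of $\D$ determined by $\rho$.

If $\|\rho-h\otimes k'\|_\D\leq1-\delta$ for some $k'$ with $\|k'\|\leq C_0$, then we take $h'=0$ and are done. Otherwise, the minimax theorem gives
\[
\max_{f\in\D}\big(\re\rho(f)-C_0\|fh\|\big)=\min_{\|k'\|\leq C_0}\|\rho-h\otimes k'\|_\D\geq1-\delta.
\]
So there is $f\in\Sigma$ with $\|fh\|\leq1/C_0$. In the same way, either we are done with $k'=0$, or there is $g\in\Sigma$ with $\|g^*k\|\leq1/C_0$.

Assume that both $f$ and $g$ exist, and let $x$ be the unit vector that Theorem \ref{T:vector} provides for $\Sigma$. The convex set $f\Sigma gx$ is at distance at least $\eps$ from the origin. Hence there is a unit vector $y$ with
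\[
\re\langle fagx,y\rangle\geq\eps,\quad a\in\Sigma.
\]
Put $h'=\sqrt s\,gx$ and $k'=\sqrt s\,f^*y$. These vectors have norm at most $K\leq C_0$. The quantity $\re(\rho(a)-\langle ah',k'\rangle)$ is at most $1-s\eps$ for $a\in\Sigma$. For $a\in\D\setminus\Sigma$ it is at most $1-\delta+sK^3=1-\delta/2\leq1-s\eps$. Since $\D$ is balanced, we conclude that
\[
\|\rho-h'\otimes k'\|_\D\leq1-s\eps.
\]
As for the cross terms, for $a\in\D$ we have
\begin{align*}
|\langle ah,k'\rangle|&\leq\|fah\|\leq\|afh\|+\eta\|h\|\leq K/C_0+\eta\|h\|,\\
|\langle ah',k\rangle|&\leq\|g^*a^*k\|\leq\|a^*g^*k\|+\eta\|k\|\leq K/C_0+\eta\|k\|.
\end{align*}
Adding the three estimates gives \eqref{Eq:step}. None of them is affected if $(h',k')$ is replaced by $(-h',-k')$.
\end{proof}

We can now prove Theorem \ref{T:A}.

\begin{theorem}\label{T:fact}
Let $\A\subset B(\cH)$ be a $K$-uniform dual algebra, let $\phi$ be a normal functional and let $h_0,k_0\in\cH$. Put $m=\|\phi-h_0\otimes k_0\|_\A$. Then there are $h,k\in\cH$ such that $\phi=h\otimes k$ on $\A$ and
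\[
\|h-h_0\|\leq C\sqrt m,\qquad\|k-k_0\|\leq C\sqrt m.
\]
\end{theorem}
\begin{proof}
Proposition \ref{P:step} applies to $\D_\A$, with $\eta=0$ and with $\delta$ depending only on $K$. Using it repeatedly, we obtain vectors $h_j,k_j$ such that
\begin{equation}\label{Eq:iterate}
\|\phi-h_j\otimes k_j\|_\A\leq\theta^jm,\qquad\|h_{j+1}-h_j\|,\ \|k_{j+1}-k_j\|\leq C_0\sqrt{\theta^jm}.
\end{equation}
Both sequences converge, and their limits have the required properties.
\end{proof}

In particular, the weak operator topology and the weak-$*$ topology coincide on every uniform dual algebra.

\subsection{Invariant subspaces}
A uniform dual algebra may have no weak-$*$ continuous character to factor. We factor the zero functional instead, and use the estimate in Theorem \ref{T:fact} to keep the vectors away from zero.

\begin{theorem}\label{T:inv}
Let $\A\subset B(\cH)$ be a uniform dual algebra. If $\A$ is infinite-dimensional, then its non-cyclic vectors are dense in $\cH$. If $\dim\cH\geq2$, then $\A$ has a non-trivial closed invariant subspace.
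\end{theorem}
\begin{proof}
Assume that $\A$ is $K$-uniform and infinite-dimensional. Then its Shilov boundary is infinite. Fix $h_0\in\cH$ and $n\geq1$. Choose pairwise disjoint open subsets $U_1,\ldots,U_n$ of the character space, each meeting the Shilov boundary. There are $u_j\in\A$ with $r(u_j)=1$ whose Gelfand transforms have modulus at most $1/n$ off $U_j$. Thus $r(\sum_j\pm u_j)\leq2$ for all signs, and averaging gives
\[
\sum_j\|u_jh_0\|^2\leq4K^2\|h_0\|^2.
\]
Pick $j$ with $\|u_jh_0\|\leq2K\|h_0\|/\sqrt n$. Pick also a unit vector $y$ such that $k_0=u_j^*y$ has norm at least $1/2$. Since $\langle ah_0,k_0\rangle=\langle au_jh_0,y\rangle$ for $a\in\A$, we have
\[
\|h_0\otimes k_0\|_\A\leq2K^2\|h_0\|/\sq    rt n.
\]
For large $n$, Theorem \ref{T:fact} with $\phi=0$ gives a vector $h$ as close to $h_0$ as we wish, together with a non-zero vector $k$ orthogonal to $\A h$. This proves the first statement, and also the second when $\A$ is infinite-dimensional. A finite-dimensional commutative algebra has a joint eigenvector.
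\end{proof}

\section{Henkin theory for uniform dual algebras}\label{S:Henkin}

The proof of hyperreflexivity requires a large supply of weak-$*$ closed ideals. We obtain them from a measure theoretic model.

\subsection{A band of Henkin measures}
We first prove Theorem \ref{T:C}.

\begin{theorem}\label{T:model}
Let $\A$ be a uniform dual algebra on a separable Hilbert space. Then there are a probability measure $\mu$ and a weak-$*$ continuous unital homomorphism $\pi:\A\to L^\infty(\mu)$ such that $\|\pi(a)\|_\infty=r(a)$ for every $a\in\A$.
\end{theorem}
\begin{proof}
Let $(b_j)$ be a weak-$*$ dense sequence in $\D_\A$. For $n\geq1$, let $\Gamma_n$ be the set of those $\phi$ in the closed unit ball of $\A_*$ such that
\[
|\phi(b_ib_j)\phi(I)-\phi(b_i)\phi(b_j)|\leq1/n,\quad1\leq i,j\leq n.
\]
By Goldstine's theorem, every character of $\A$ is a pointwise limit of elements of $\Gamma_n$. Hence $\sup_{\phi\in\Gamma_n}|\phi(a)|=r(a)$ for $a\in\A$. Since $\Gamma_n$ is balanced, its closed convex hull is the unit ball of $\A_*$. By successive approximation, each element of that ball can therefore be written as
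\begin{equation}\label{Eq:decomp}
(1+4^{-n})\sum_{i=1}^\infty c_i\phi_i,\quad\text{where }\phi_i\in\Gamma_n,\ c_i\geq0,\ \sum_ic_i=1.
\end{equation}

Fix $\rho\in\A_*$ of norm $1$. Decompose $\rho$ as in \eqref{Eq:decomp} with $n=1$, decompose each resulting functional with $n=2$, and so on. We obtain functionals $\phi_\sigma\in\Gamma_n$ for $\sigma\in\bN^n$. The coefficients are the transition probabilities of a probability measure $\mu_\rho$ on $\bN^\bN$. For $a\in\A$, the functions
\[
\omega\mapsto\phi_{(\omega_1,\ldots,\omega_n)}(a)\prod_{j=1}^n(1+4^{-j})
\]
form a martingale, bounded by $2r(a)$ and with mean $\rho(a)$. Let $\Phi(a)\in L^\infty(\mu_\rho)$ be its limit.

The integral of $\Phi(a)$ over a cylinder set is a normal functional of $a$. The indicator functions of cylinders span a dense subspace of $L^1(\mu_\rho)$, so $\Phi$ is weak-$*$ continuous. The identity
\[
\Phi(ab)\Phi(I)=\Phi(a)\Phi(b)
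\]
holds for $a=b_i$ and $b=b_j$ by the definition of $\Gamma_n$. It then holds for all $a,b\in\A$ by separate weak-$*$ continuity. Taking $b=a$, we see that $\Phi(a)$ vanishes almost everywhere off the set $\Omega_\rho=\{\Phi(I)\neq0\}$, which therefore has positive measure.

On $\Omega_\rho$, put $\pi_\rho(a)=\Phi(a)/\Phi(I)$. This map is unital, linear and multiplicative. Since $|\pi_\rho(a)|^j|\Phi(I)|\leq2r(a)^j$ for all $j$, we have $\|\pi_\rho(a)\|_\infty\leq r(a)$. Since $\Phi(I)L^1(\Omega_\rho)$ is dense in $L^1(\Omega_\rho)$, the map $\pi_\rho$ is weak-$*$ continuous. Finally,
\[
|\rho(a)|=\Big|\int_{\Omega_\rho}\pi_\rho(a)\Phi(I)\,d\mu_\rho\Big|\leq2\|\pi_\rho(a)\|_\infty.
\]
Let $\pi$ be the direct sum of the maps $\pi_\rho$ as $\rho$ runs through a dense sequence in the unit sphere of $\A_*$. Then $r(a)/2\leq\|\pi(a)\|_\infty\leq r(a)$. Applying this to the powers of $a$ completes the proof.
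\end{proof}

Thus the functionals $a\mapsto\int\pi(a)w\,d\mu$, for $w\in L^1(\mu)$, are exactly the normal functionals on $\A$.

\subsection{Pure algebras}
Let $\A$ be a uniform dual algebra. For $u\in\A$, let $\J_u$ be the weak-$*$ closure of $u\A$. We call $u$ \emph{full} if
\[
\lim_{n\to\infty}r(ua^n)^{1/n}=r(a),\quad a\in\A.
\]
We call $\A$ \emph{pure} if for every normal functional $\rho$ and every $\eps>0$ there is a full element $u$ such that $|\rho|<\eps$ on $\D_\A\cap\J_u$.

The next proof uses Cauchy transforms of annihilating measures, in the manner of Thomson \cite{thomson} and Trent \cite{trent}.

\begin{proposition}\label{P:pure}
Let $\A$ be a $K$-uniform dual algebra on a separable Hilbert space. There is an invertible operator $X$ with $\|X\|\|X^{-1}\|\leq K^2$ such that $X\A X^{-1}$ is the direct sum of a commutative von Neumann algebra and a pure $K^3$-uniform dual algebra. Either summand may be absent.
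\end{proposition}
\begin{proof}
By Theorem \ref{T:model}, we may identify $\A$ with a weak-$*$ closed subalgebra of $L^\infty(\mu)$. Let $\fW\subset L^\infty(\mu)$ be the von Neumann algebra that it generates. Let $e$ be the largest projection in $\fW$ with $e\fW\subset\A$.

We claim that $(1-e)\A$ is pure if it is non-zero. Restricting to the set $\{e=0\}$, we may assume for this purpose that $e=0$. Let $\mathscr{F}$ be the set of those $u\in\A$ that are non-zero almost everywhere. Its elements are full, and it is closed under products. Let $b\in\bigcap_{u\in\mathscr{F}}\J_u$, let $a\in\A$, and let $w\in L^1(\mu)$ annihilate $\A$. For almost every $\lambda\in\bC$ with respect to area, we have $a-\lambda\in\mathscr{F}$ and, by Fubini's theorem, $w/(a-\lambda)\in L^1(\mu)$. The latter function annihilates $\J_{a-\lambda}$, so that
\[
\int\frac{bw}{a-\lambda}\,d\mu=0.
\]
In other words, the image under $a$ of the measure $bw\,d\mu$ has a Cauchy transform that vanishes almost everywhere. This image is therefore zero \cite[Section II.8]{gamelin}, and in particular $\int\ol abw\,d\mu=0$. As $w$ was arbitrary, $\ol ab\in\A$. The products $a'\ol a$ with $a,a'\in\A$ span a weak-$*$ dense subspace of $\fW$, so $\fW b\subset\A$. The weak-$*$ closure of $\fW b$ has the form $e'\fW$ for a projection $e'$. Since $e=0$, we infer that $b=0$.

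Consequently, given $\rho$ and $\eps$, the weak-$*$ compact sets
\[
\{a\in\D_\A\cap\J_u:|\rho(a)|\geq\eps\},\quad u\in\mathscr{F},
\]
have empty intersection. They are directed downwards, so one of them is empty. This proves the claim.

We return to the general case. The elements $v+(1-e)$, with $v$ unitary in $e\fW$, form an abelian group of operators of norm at most $K$. Averaging the inner product with an invariant mean, as in \cite{dixmier}, we obtain $X$ with $\|X\|\|X^{-1}\|\leq K^2$ that conjugates this group to a group of unitary operators. The group contains $1-2e$, so $XeX^{-1}$ is an orthogonal projection. The weak-$*$ closed algebra $X(e\fW)X^{-1}$ is spanned by a group of unitary operators on the range of this projection, so it is a von Neumann algebra. The other summand is $K^3$-uniform, and it is pure because purity is preserved by similarities.
\end{proof}

Given closed subspaces $\M\subset\N$ that are invariant for $\A$, let $P_1,P_2,P_3$ be the orthogonal projections onto $\M$, $\N\ominus\M$ and $\N^\perp$ respectively. Then $P_iaP_j=0$ for $a\in\A$ and $i>j$. The next lemma places a given vector functional in the middle block, while the two outer blocks still carry every normal functional.

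\begin{lemma}\label{L:split}
Let $\A\subset B(\cH)$ be a pure $K$-uniform dual algebra, let $h,k\in\cH$ and let $\eps>0$. Then there are closed invariant subspaces $\M\subset\N$ such that the following statements hold.
\begin{enumerate}[{\rm (i)}]
\item We have $\|P_3h\|<\eps$ and $\|P_1k\|<\eps$.
\item For every normal functional $\psi$ there are $x,y\in(P_1+P_3)\cH$ of norm at most $C\|\psi\|_\A^{1/2}$ such that
\[
\psi(a)=\langle(P_1aP_1+P_3aP_3)x,y\rangle,\quad a\in\A.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The distance in $\A_*$ from $h\otimes k$ to the preannihilator of $\J_u$ is the supremum of $|h\otimes k|$ over $\D_\A\cap\J_u$. By purity and Theorem \ref{T:fact}, there are thus a full element $u$ and vectors $h',k'$ with $\|h'-h\|<\eps$ and $\|k'-k\|<\eps$, such that $h'\otimes k'$ vanishes on $u\A$. Put
\[
\M=\{z\in\cH:\A z\perp k'\},\qquad\N=\{z\in\cH:uz\in\M\}.
\]
These are closed invariant subspaces with $\M\subset\N$. We have $h'\in\N$ and $k'\perp\M$, which gives (i).

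The formula $\pi_0(a)=P_1aP_1+P_3aP_3$ defines a unital, contractive, weak-$*$ continuous representation of $\A$ on $(P_1+P_3)\cH$. Let $a\in\A$. The operator $ua^n$ is block upper triangular and its middle diagonal block is zero. Therefore
\[
r(ua^n)\leq r(\pi_0(ua^n))\leq r(u)\,r(\pi_0(a))^n.
\]
Since $u$ is full, $r(\pi_0(a))=r(a)$. Hence $\pi_0$ is bounded below, and it is a weak-$*$ homeomorphism onto a $K$-uniform dual algebra. Statement (ii) is Theorem \ref{T:fact} for $\pi_0(\A)$, with $h_0=k_0=0$.
\end{proof}

\section{Hyperreflexivity}\label{S:hyper}

The idea is simplest for reflexivity. One shows that the algebra of all $T$ with $\beta_\A(T)=0$ is again uniform. A normal functional on it that annihilates $\A$ is then a vector functional, and so must vanish. To obtain a distance estimate, we carry out this plan in an ultraproduct.

Recall that $\beta=\beta_\A$ is a weak-$*$ lower semicontinuous seminorm that vanishes on $\A$. It satisfies
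\[
\beta(T)=\sup\{|\langle Th,k\rangle|:\|h\|,\|k\|\leq1,\ k\perp\A h\}
\]
and $\beta(ST)\leq\beta(S)\|T\|+\|S\|\beta(T)$.

\subsection{A H\"older estimate}
What matters in the next inequality is that the exponent $3/4$ exceeds $2/3$.

\begin{lemma}\label{L:holder}
Let $\A\subset B(\cH)$ be a $K$-uniform dual algebra. For all $T\in B(\cH)$ and $h,k\in\cH$,
\[
|\langle Th,k\rangle|\leq C\beta(T)\|h\|\|k\|+C\|T\|\,(\|h\|\|k\|)^{1/4}\,\|h\otimes k\|_\A^{3/4}.
\]
\end{lemma}
\begin{proof}
We may assume that $\|T\|\leq1$. Let $h,k$ be unit vectors with $\langle Th,k\rangle\geq0$, and put $m=\|h\otimes k\|_\A\leq K$. By Theorem \ref{T:fact}, moving $h$ and $k$ by at most $C\sqrt m$ produces a vector functional that annihilates $\A$. Hence $\langle Th,k\rangle\leq C\beta(T)+C\sqrt m$. By homogeneity,
\begin{equation}\label{Eq:half}
|\langle Tx,y\rangle|\leq C\beta(T)\|x\|\|y\|+C(\|x\|\|y\|)^{1/2}\|x\otimes y\|_\A^{1/2},\quad x,y\in\cH.
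\end{equation}

We now follow the iteration \eqref{Eq:iterate} more closely, with $\phi=0$ and $(h_0,k_0)=(h,k)$. Put $m_j=\theta^jm$. All the vectors $h_j,k_j$ have norm at most $C$. Let $(h',k')$ be the increment at step $j$, and consider the three cases in Proposition \ref{P:step}.

If $h'=0$, then $\|h_j\otimes k'\|_\A\leq2m_j$ and $\|h_j\|\|k'\|\leq Cm_j^{1/2}$. By \eqref{Eq:half},
\[
|\langle Th_j,k'\rangle|\leq C\beta(T)m_j^{1/2}+Cm_j^{3/4}.
\]
The case $k'=0$ is symmetric. In the third case, we choose the sign of $(h',k')$ so that $\re(\langle Th',k_j\rangle+\langle Th_j,k'\rangle)\geq0$, and note that $|\langle Th',k'\rangle|\leq Cm_j$. In all cases,
\[
\re\langle Th_j,k_j\rangle\leq\re\langle Th_{j+1},k_{j+1}\rangle+C\beta(T)m_j^{1/2}+Cm_j^{3/4}.
\]
The limit of $h_j\otimes k_j$ annihilates $\A$, so $\lim_j|\langle Th_j,k_j\rangle|\leq C\beta(T)$. Summing over $j$ gives $\langle Th,k\rangle\leq C\beta(T)+Cm^{3/4}$. The general case follows by homogeneity.
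\end{proof}

\subsection{The asymptotic algebra}\label{SS:asym}
Let $\A\subset B(\cH)$ be a $K$-uniform dual algebra and let $R\geq1$. For $S\in B(\cH)$, put
\[
\nu_R(S)=\sup\{|\langle Sh,k\rangle|:\|h\otimes k\|_\A\leq1,\ \|h\|\|k\|\leq R\}.
\]
This is a weak-$*$ lower semicontinuous norm on $B(\cH)$. It satisfies
\begin{equation}\label{Eq:nu}
\|S\|/K\leq\nu_R(S)\leq R\|S\|,\qquad\nu_R\leq r\text{ on }\A.
\end{equation}

Fix a sequence of pure $K$-uniform dual algebras $\A_n\subset B(\cH_n)$ and a free ultrafilter on $\bN$. Limits in $n$ are taken along this ultrafilter, and ``for most $n$'' means for all $n$ in one of its members. Let $\uH$ be the Hilbert space ultraproduct of the spaces $\cH_n$. A bounded sequence of operators $S_n\in B(\cH_n)$ defines an operator $S=(S_n)$ on $\uH$, with $\|S\|=\lim_n\|S_n\|$. Put
\[
\R=\{(S_n):\lim_n\beta_{\A_n}(S_n)=0\},\qquad\uD=\{(a_n):a_n\in\D_{\A_n}\}.
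\]
Then $\R$ is a unital Banach algebra, and $\uD\subset\R$ is convex, balanced and closed under products. For $h=(h_n)$ and $k=(k_n)$ in $\uH$, and for $S\in\R$, put
\[
[h,k]=\sup_{a\in\uD}|\langle ah,k\rangle|=\lim_n\|h_n\otimes k_n\|_{\A_n}
\]
and
\[
\nu_R(S)=\lim_n\nu_R(S_n)=\sup\{|\langle Sh,k\rangle|:[h,k]\leq1,\ \|h\|\|k\|\leq R\}.
\]
Finally, let $\nu(S)=\sup_R\nu_R(S)$.

\begin{proposition}\label{P:asym}
The following statements hold.
\begin{enumerate}[{\rm (i)}]
\item For every $S\in\R$ we have $\nu(S)=r(S)$ and $\|S\|\leq Kr(S)$. In particular, $\R$ is commutative.
\item For every $\delta>0$ there is $R\geq1$ such that $(1-\delta)r\leq\nu_R\leq r$ on $\R$.
\item For $S\in\R$ and $h,k\in\uH$ we have $|\langle Sh,k\rangle|\leq r(S)[h,k]$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: triangular form.} Fix $h,k\in\uH$ with $[h,k]\leq1$, and apply Lemma \ref{L:split} to $h_n,k_n$ with $\eps=1/n$. We obtain orthogonal projections $P_1,P_2,P_3$ on $\uH$, with sum $I$, such that $P_3h=0$ and $P_1k=0$. By the definition of $\R$, we have $P_iSP_j=0$ for $S\in\R$ and $i>j$. Hence
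\[
S\mapsto\wt S=P_1SP_1+P_2SP_2+P_3SP_3
\]
is a contractive homomorphism on $\R$, and
\begin{equation}\label{Eq:middle}
\langle Sh,k\rangle=\langle\wt SP_2h,P_2k\rangle,\quad S\in\R.
\end{equation}
Put $\uH_0=(P_1+P_3)\uH$, and for $x,y\in\uH$ put $[x,y]^\sim=\sup_{a\in\uD}|\langle\wt ax,y\rangle|$. For $0<s\leq1$, let
\[
x_s=(P_1+sP_2+s^2P_3)x,\qquad y_s=(P_1+s^{-1}P_2+s^{-2}P_3)y.
\]
Then $\langle Sx_s,y_s\rangle=\sum_{i\leq j}s^{j-i}\langle P_iSP_jx,y\rangle$, whence
\begin{equation}\label{Eq:scale}
|\langle Sx_s,y_s\rangle-\langle\wt Sx,y\rangle|\leq3s\|S\|\|x\|\|y\|,\quad S\in\R.
\end{equation}
We also obtain
\begin{equation}\label{Eq:scale2}
[x_s,y_s]\leq[x,y]^\sim+3Ks\|x\|\|y\|,\qquad\|x_s\|\|y_s\|\leq s^{-2}\|x\|\|y\|.
\end{equation}
If $[x,y]^\sim=0$, then Lemma \ref{L:holder} and \eqref{Eq:scale2} give
\[
|\langle Sx_s,y_s\rangle|\leq Cs^{-1/2}s^{3/4}\|S\|\|x\|\|y\|,\quad S\in\R.
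\]
Letting $s\to0$ and using \eqref{Eq:scale}, we conclude that
\begin{equation}\label{Eq:zero}
[x,y]^\sim=0\quad\text{implies}\quad\langle\wt Sx,y\rangle=0\text{ for every }S\in\R.
\end{equation}

\emph{Step 2: $\nu$ is an equivalent algebra norm.} By Lemma \ref{L:split}(ii), there are $x,y\in\uH_0$ of norm at most $C$ such that $\langle\wt ax,y\rangle=\langle ah,k\rangle$ for $a\in\uD$. By \eqref{Eq:middle}, we have $[P_2h+x,P_2k-y]^\sim=0$. Hence \eqref{Eq:zero} gives
\[
\langle Sh,k\rangle=\langle\wt Sx,y\rangle,\quad S\in\R.
\]
Since $h$ and $k$ were arbitrary subject to $[h,k]\leq1$, we infer that $\nu(S)\leq C\|S\|$. Combining the same identity with \eqref{Eq:scale}, \eqref{Eq:scale2} and \eqref{Eq:nu}, we also obtain
\begin{equation}\label{Eq:stable}
\nu(S)\leq(1+Cs)\,\nu_R(S)\quad\text{for }S\in\R,\ 0<s\leq1\text{ and }R\geq Cs^{-2}.
\end{equation}

Thus $\nu$ is a norm on $\R$ equivalent to the operator norm. For all $S\in\R$ and $x,y\in\uH$, we have
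\begin{equation}\label{Eq:dom}
|\langle Sx,y\rangle|\leq\nu(S)[x,y]\quad\text{and}\quad|\langle\wt Sx,y\rangle|\leq\nu(S)[x,y]^\sim.
\end{equation}
The first inequality holds by homogeneity. The second follows by applying the first to $x_s,y_s$ and letting $s\to0$. By the Hahn--Banach theorem, if $\nu(S)\leq1$ then
\begin{equation}\label{Eq:orbit}
Sx\in\ol{\{ax:a\in\uD\}}\quad\text{and}\quad\wt Sx\in\ol{\{\wt ax:a\in\uD\}},\qquad x\in\uH.
\end{equation}
If also $\nu(S')\leq1$, then two applications of \eqref{Eq:orbit} show that $S'Sx\in\ol{\uD x}$ for every $x$. Hence $\nu(S'S)\leq1$, and $\nu$ is submultiplicative.

\emph{Step 3: $\nu$ preserves squares.} Let $S\in\R$ with $\nu(S)=1$ and let $\eps>0$. Choose $\delta$ as in Lemma \ref{L:product} with $N=2$. Choose $h,k\in\uH$ with $[h,k]\leq1$ and $\langle Sh,k\rangle>1-\delta$, and carry out Step 1 for this pair. Put
\[
\Sigma=\{a\in\uD:\re\langle ah,k\rangle>1-\delta\}.
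\]
If $(a_n)\in\Sigma$ with $a_n\in\D_{\A_n}$, then for most $n$ the operator $a_n$ lies in the $\delta$-slice of $\D_{\A_n}$ determined by $h_n\otimes k_n$. Apply Lemma \ref{L:product} to these slices, and then apply Lemma \ref{L:split}(ii) to the resulting functionals. We obtain $x,y\in\uH_0$ such that
\[
[x,y]^\sim\leq1\quad\text{and}\quad\re\langle\wt a\,\wt b\,x,y\rangle\geq1-\eps,\quad a,b\in\Sigma.
\]

Let $z\in\uH_0$. By \eqref{Eq:orbit}, we can approximate $\wt S(P_2h+z)$ by vectors $\wt a(P_2h+z)$ with $a\in\uD$. The components in $P_2\uH$, together with \eqref{Eq:middle}, show that $a\in\Sigma$ once the approximation is close enough. The components in $\uH_0$ then show that
\[
\wt Sz\in\ol{\{\wt az:a\in\Sigma\}}.
\]
Using this for $z=\wt Sx$ and for $z=x$, we see that $\wt S^2x$ is a limit of vectors $\wt a\,\wt b\,x$ with $a,b\in\Sigma$. By \eqref{Eq:dom},
\[
\nu(S^2)\geq\re\langle\wt S^2x,y\rangle\geq1-\eps.
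\]

We have shown that $\nu(S^2)=\nu(S)^2$ on $\R$, so $\nu=r$ by the spectral radius formula. Statement (i) now follows from \eqref{Eq:nu} and Lemma \ref{L:ball}(i). Statement (ii) follows from \eqref{Eq:stable}, and statement (iii) from \eqref{Eq:dom}.
\end{proof}

\subsection{The distance estimate}
We are ready to prove Theorem \ref{T:D}.

\begin{theorem}\label{T:hyper}
Let $\A$ be a $K$-uniform dual algebra on a separable Hilbert space $\cH$. Then $\dist(T,\A)\leq C\beta_\A(T)$ for every $T\in B(\cH)$.
\end{theorem}
\begin{proof}
Conjugation by $X$ changes each side of the inequality by a factor of at most $\|X\|\|X^{-1}\|$. Commutative von Neumann algebras satisfy the inequality with constant $4$ \cite[Theorem 9.6]{davnest}. If $\A=\A'\oplus\A''$, then the off-diagonal corners of $T$ have norm at most $\beta_\A(T)$, while the diagonal corners $T',T''$ satisfy $\beta_{\A'}(T'),\beta_{\A''}(T'')\leq\beta_\A(T)$. By Proposition \ref{P:pure}, it therefore suffices to treat pure algebras, for each value of $K$.

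Suppose that the result fails for these. Since the distance to a weak-$*$ closed subspace is attained, there are pure $K$-uniform dual algebras $\A_n\subset B(\cH_n)$ and operators $T_n$ such that
\[
\|T_n\|=\dist(T_n,\A_n)=1,\qquad\beta_{\A_n}(T_n)\leq1/n.
\]
We use the notation of Subsection \ref{SS:asym}. Note that $T=(T_n)$ lies in $\R$. Let $N=N(K)$. Choose $0<\delta<1/2$ with
\[
4N\delta+6N\sqrt{N\delta}\leq1/4,
\]
and then choose $R$ as in Proposition \ref{P:asym}(ii). Put
\[
\X_n=\A_n+\bC T_n,\qquad\cC_n=\{S\in\X_n:\nu_R(S)\leq1-\delta\}.
\]
By \eqref{Eq:nu}, the set $\cC_n$ is a disc of operators of norm at most $K$. It contains $\frac12\D_{\A_n}$ and $T_n/(2R)$. For $S\in\X_n$ we have $\beta_{\A_n}(S)\leq\|S\|/n$. Hence bounded sequences from the spaces $\X_n$ define a subspace $\X\subset\R$, and sequences from the discs $\cC_n$ define elements of spectral radius at most $1$. We check that Proposition \ref{P:step} applies to $\cC_n$ for most $n$.

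\emph{Tameness.} Since $\R$ is commutative, the numbers
\[
\eta_n=\sup_{f,g\in\cC_n}\|fg-gf\|
\]
satisfy $\lim_n\eta_n=0$. Moreover, $\cC_n$ is $(K,N)$-tame for most $n$. Otherwise, we could pass to the limit in a sequence of counterexamples with $\|p\|_1=1$. This would give a polynomial $p$ and elements $f_j\in\R$ with $r(f_j)\leq1$ such that $\|p(f_1,\ldots,f_N)\|\geq K\|p\|_\infty+1/N$, contrary to Proposition \ref{P:asym}(i).

\emph{Thickness.} We claim that for most $n$, all $\delta$-slices of $\cC_n$ are $N$-thick. Suppose not. Then for most $n$ there are a normal functional $\rho_n$ with $\|\rho_n\|_{\cC_n}=1$, a corresponding $\delta$-slice $\Sigma_n$, and an operator $q_n$ in the weak-$*$ closed convex hull of $\Sigma_n^N$ with $\|q_n\|<1/2$. Since $\beta_{\A_n}(q_n)\leq NK^N/n$, the operator $q=(q_n)$ lies in $\R$. Let $\Sigma\subset\R$ be the set of operators defined by sequences from the sets $\Sigma_n$, and fix $f_0=(f_{0,n})\in\Sigma$.

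We have $(1-\delta)|\rho_n|\leq\nu_R$ on $\X_n$. Thus the functional $(S_n)\mapsto(1-\delta)\lim_n\rho_n(S_n)$ on $\X$ is dominated by $r$, and it extends to $\R$ with the same bound. Its real part is at least $1-2\delta$ on $\Sigma$. By Lemma \ref{L:measure},
\[
\nu_R(f_0^{N-1}f)\geq(1-\delta)(1-2N\delta)\geq1-3N\delta,\quad f\in\Sigma.
\]
It follows that for most $n$ we have $\nu_R>1-4N\delta$ on the convex weak-$*$ compact set $f_{0,n}^{N-1}\Sigma_n$. By separation, there is a normal functional $\psi_n$ on $B(\cH_n)$ with $|\psi_n|\leq\nu_R$ and with $\re\psi_n\geq1-4N\delta$ on that set.

The functional $\psi=\lim_n\psi_n$ on $\R$ is dominated by $r$. By Lemma \ref{L:measure} and the choice of $\delta$, we have $\re\psi\geq3/4$ on $\Sigma^N$. So for most $n$ we have $\re\psi_n\geq2/3$ on $\Sigma_n^N$, and hence at $q_n$. This gives
\[
2/3\leq|\psi(q)|\leq r(q)\leq\|q\|\leq1/2,
\]
which is absurd. The claim is proved.

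\emph{Conclusion.} Choose normal functionals $\phi_n$ that annihilate $\A_n$, with $\phi_n(T_n)=1$ and $\|\phi_n\|\leq2$. Then $\|\phi_n\|_{\cC_n}\leq2K$. Fix $j\geq1$. For most $n$, apply Proposition \ref{P:step} to $\cC_n$ and $\phi_n$ a total of $j$ times, starting from the pair $(0,0)$. The constants $C_0$ and $\theta$ do not depend on $n$, and $\lim_n\eta_n=0$. By induction on $j$, the resulting vectors $h_n,k_n$ are bounded in $n$ and satisfy
\[
\lim_n\|\phi_n-h_n\otimes k_n\|_{\cC_n}\leq2K\theta^j.
\]
Let $h=(h_n)$ and $k=(k_n)$. Testing on $\frac12\D_{\A_n}$ and on $T_n/(2R)$, we find
\[
[h,k]\leq4K\theta^j,\qquad|1-\langle Th,k\rangle|\leq4KR\theta^j.
\]
But $|\langle Th,k\rangle|\leq[h,k]$ by Proposition \ref{P:asym}(iii). For large $j$ this is a contradiction.
\end{proof}

\section{Examples}\label{S:Ex}

In this section all Hilbert spaces are separable.

\subsection{Functional calculi}
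Let $\Omega\subset\bC^d$ be a domain. The algebra $H^\infty(\Omega)$ is weak-$*$ closed in $L^\infty(\Omega)$.

\begin{corollary}\label{C:calculus}
Let $\pi:H^\infty(\Omega)\to B(\cH)$ be a unital weak-$*$ continuous homomorphism that is bounded below. Then every weak-$*$ continuous functional on $H^\infty(\Omega)$ has the form $f\mapsto\langle\pi(f)h,k\rangle$. Moreover, the range of $\pi$ is hyperreflexive, with a constant depending only on $\|\pi\|$.
\end{corollary}
\begin{proof}
The map $\pi$ is a weak-$*$ homeomorphism onto a dual algebra, and $r(\pi(f))=\|f\|_\infty$ by the spectral radius formula. The range is thus $\|\pi\|$-uniform. Apply Theorems \ref{T:fact} and \ref{T:hyper}.
\end{proof}

The same proof works for every unital weak-$*$ closed subalgebra of a space $L^\infty(\mu)$. Note that $\pi$ is not assumed to be completely bounded. If $\Omega$ is the ball or the polydisc, then the polynomials are weak-$*$ dense in $H^\infty(\Omega)$, and the range of $\pi$ is the dual algebra generated by the tuple $(\pi(z_1),\ldots,\pi(z_d))$.

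We can now settle the problem with which we began.

\begin{corollary}\label{C:ball}
Let $T$ be a commuting $d$-tuple on $\cH$ with a weak-$*$ continuous $\HB$-functional calculus. The following statements are equivalent.
\begin{enumerate}[{\rm (i)}]
\item The functional calculus is bounded below.
\item For every Henkin measure $\mu$ on $\bS_d$ there are $h,k\in\cH$ satisfying \eqref{Eq:intro}.
\end{enumerate}
When they hold, the dual algebra generated by $T$ is hyperreflexive.
\end{corollary}
\begin{proof}
The Henkin measures induce exactly the weak-$*$ continuous functionals on $\HB$. Hence Corollary \ref{C:calculus} shows that (i) implies both (ii) and the last statement. If (ii) holds, then the preadjoint of the functional calculus is surjective, because $\AB$ is weak-$*$ dense in $\HB$. This gives (i).
\end{proof}

\subsection{Algebras of hyponormal operators}
In the next example no domain is given in advance.

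\begin{corollary}
Let $\A_0\subset B(\cH)$ be a unital algebra consisting of hyponormal operators, such as the algebra generated by a jointly subnormal family. Then the weak-$*$ closure of $\A_0$ has property $(\mathbb{A}_1)$ and is hyperreflexive, with an absolute constant.
\end{corollary}
\begin{proof}
By convexity, each element $a$ of the weak-$*$ closure is the strong limit of a net $(a_i)$ in $\A_0$. For $x\in\cH$ we have
\[
\|a^*x\|\leq\liminf_i\|a_i^*x\|\leq\lim_i\|a_ix\|=\|ax\|.
\]
So $a$ is hyponormal, and therefore $\|a\|=r(a)$. Thus the closure is $1$-uniform.
\end{proof}

\subsection{Henkin functionals and analytic triples}
We finish in the setting of \cite{CT}. Let $\A\subset\fT\subset B(\cH)$, where $\fT$ is a unital $\rC^*$-algebra and $\A$ is a unital norm-closed subalgebra. Let $\mathscr{B}$ be the set of those $\phi\in\fT^*$ that are Henkin on $\A$. This means that $\phi(a_i)\to0$ for every bounded net $(a_i)$ in $\A$ that tends to $0$ weak-$*$. We refer to \cite[Section 4.2]{CT} for the notions of analytic and coanalytic triples.

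\begin{corollary}
Assume that the weak-$*$ closure $\mathcal{L}$ of $\A$ is uniform. Then the following statements hold.
\begin{enumerate}[{\rm (i)}]
\item If the unit ball of $\A$ is weak-$*$ dense in that of $\mathcal{L}$, then
\[
\mathscr{B}=\{(h\otimes k)|_\fT+\alpha:h,k\in\cH,\ \alpha\in\A^\perp\}.
\]
\item If $\A$ is infinite-dimensional and $\fT$ contains the compact operators, then the triple $\A\subset\fT\subset B(\cH)$ is both analytic and coanalytic.
\end{enumerate}
\end{corollary}
\begin{proof}
(i) Under the density hypothesis, \cite[Proposition 4.1]{CT} states that the Henkin functionals on $\A$ are the restrictions of the normal functionals. Apply Theorem \ref{T:fact} to $\mathcal{L}$.

(ii) By \cite[Proposition 4.2]{CT}, a triple in which $\fT$ contains the compact operators is analytic as soon as the algebra $\{a^*:a\in\A\}$ has a dense set of non-cyclic vectors. The weak-$*$ closure of that algebra is uniform, so Theorem \ref{T:inv} provides such a set. Coanalyticity for $\A$ is, by definition, analyticity for $\{a^*:a\in\A\}$, and it follows in the same way.
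\end{proof}

Statement (i) is a Valskii decomposition in which the normal part has rank one. Statement (ii) shows that both absolute continuity conclusions of \cite[Theorem 4.4]{CT} hold for all these triples.

\end{document}
```

Typographical correction: the last display in the proof of Theorem 3.5 should read `\|h_0\otimes k_0\|_\A\leq2K^2\|h_0\|/\sqrt n`.
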